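# Hardy potentials and the geometric control condition: a counterexample to the controllability of waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A_\lambda=-\Delta-\lambda/|x|^2$ act with Dirichlet conditions in a smooth bounded domain of $\mathbb R^N$, $N\ge3$, with the pole inside the domain or on its boundary. We prove that the Bardos–Lebeau–Rauch theorem is false for the associated wave equation. For each $\lambda\ne0$ in the Hardy range, outside a countable set, we construct a domain and a control region that satisfy the geometric control condition and for which observability and exact controllability fail in every time. In dimension three every attractive coupling is covered, from arbitrarily small ones to the critical one. Diffraction at the pole traps the waves, although no ray is trapped.

**Résumé.** Nous montrons que la condition de contrôle géométrique n'entraîne ni l'observabilité ni la contrôlabilité exacte des ondes en présence d'un potentiel de Hardy, que le pôle soit intérieur ou situé au bord.

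**Version française abrégée.** Le Théorème 2 fournit un profil angulaire compatible avec la diffraction au pôle, ainsi qu'une application de retour qui le conserve sans avoir d'orbite captive. Le Théorème 4 réalise cette application par des miroirs. On en déduit des quasi-modes invisibles depuis la zone de contrôle (Théorème 5), puis le défaut d'observabilité, de contrôlabilité et de stabilisation (Théorèmes 6 à 8).

## 1. Introduction

Let $\Omega\subset\mathbb R^N$, $N\ge3$, be a smooth, bounded, connected open set, with boundary $\Gamma$ and outward normal $\nu$. We treat two positions of the pole together.

- **(I)** $0\in\Omega$. We set $\kappa=(N-2)/2$.
- **(B)** $0\in\Gamma$, and $\Omega$ coincides with $\{x_N>0\}$ near $0$. We set $\kappa=N/2$.

In both cases $\kappa^2$ is the optimal constant in Hardy's inequality (see [4, 23]):
$$\int_\Omega|\nabla u|^2dx+C\int_\Omega u^2dx\ge\kappa^2\int_\Omega\frac{u^2}{|x|^2}dx,\qquad u\in C_0^\infty(\Omega).\tag1$$

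In the Hardy range, the wave equation for $A_\lambda$ is exactly controllable from $\{x\in\Gamma: x\cdot\nu\ge0\}$. This is due to Vancostenoble and Zuazua [22] for an interior pole and to Cazacu [4, 5] for a boundary pole. Both proofs use a multiplier centred at the pole. The treatment of other control regions is the first open problem listed in [5].

For $\lambda=0$ the control regions are described by the theorem of Bardos, Lebeau and Rauch [1, 2, 3]. We say that an open set $\Gamma_0\subset\Gamma$ satisfies the *geometric control condition* (GCC) if, for some $T_0$, every generalized ray of length $T_0$ meets $\Gamma_0$ transversally or at a strictly gliding point. Such points are non-diffractive in the sense of [1]. The rays are those of the free equation, and all of them are tested where the flow is not unique. GCC implies exact controllability for $\lambda=0$.

One might expect the same for $\lambda\neq0$. The potential does not change the rays, a diffracted wave is weaker than the incident one unless the latter focuses (see [16, 18]), and several poles in free space do not trap energy [7]. We show that this expectation is wrong. For integers $\ell\ge0$ put
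$$\mu_\ell=\sqrt{(\ell+\kappa)^2-\lambda},\qquad \beta_\ell=\frac\pi2(\ell+\kappa-\mu_\ell)=\frac{\pi\lambda}{2(\ell+\kappa+\mu_\ell)},$$
and call $\lambda\le\kappa^2$ *non-resonant* if
$$\sin\beta_0\ne0\quad\text{and}\quad\sin(\beta_0-\beta_\ell)\ne0\ \text{ for all }\ell\ge1.\tag2$$

**Our main result is that, for every non-resonant $\lambda$ and in both cases (I) and (B), there is a pair $(\Omega,\Gamma_0)$ satisfying GCC for which the wave equation is neither observable nor exactly controllable in any time** (Theorems 6 and 7).

Only countably many $\lambda$ are resonant, because $\beta_0$ and $\beta_0-\beta_\ell$ increase strictly with $\lambda$. Moreover (2) holds whenever $0<|\beta_0|<\pi$, because $|\beta_\ell|$ decreases strictly with $\ell$. This covers all small $\lambda\ne0$. It also covers the whole range $0<\lambda\le\kappa^2$ when $\kappa<2$, in particular $0<\lambda\le1/4$ in case (I) and $0<\lambda\le9/4$ in case (B) for $N=3$.

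The mechanism is as follows. A wave focused exactly on the pole is diffracted at leading order. We arrange mirrors that refocus it indefinitely. Every ray eventually escapes towards $\Gamma_0$, but in the directions of escape the diffracted wave cancels the transmitted one exactly.

To our knowledge no such example was known. Liao, Lü and Zhang [13] recently gave a counterexample under GCC with a time-dependent potential, based on a failure of unique continuation. Here the operator is fixed and the obstruction occurs at high frequency. Potentials singular on the whole boundary form a different problem, for which we refer to [12].

Our domains depend on $\lambda$ and are far from convex. In case (B) they are not contained in a half-space. We make no claim about resonant $\lambda$, the Schrödinger equation, or the off-centre multiplier regions considered in [5].

## 2. The space $H_\lambda$, scattering at the pole and main elliptic results

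For $\lambda\le\kappa^2$, let $H_\lambda$ be the completion of $C_0^\infty(\Omega)$ for the norm
$$\|u\|_{H_\lambda}^2=\int_\Omega\Big(|\nabla u|^2-\lambda\frac{|u|^2}{|x|^2}+C_0|u|^2\Big)dx,$$
where $C_0$ exceeds the constant $C\ge0$ in (1). This norm controls the $H^1$ norm away from the origin. The operator $A_\lambda$ is the Friedrichs extension.

**Notations.** Write $x=r\theta$. The set of directions $\mathbb S$, the map $\iota$ and the weight $\varpi$ are:

- in case (I), $\mathbb S=S^{N-1}$, $\iota\theta=-\theta$ and $\varpi=1$;
- in case (B), $\mathbb S=S^{N-1}\cap\{\theta_N\ge0\}$, $\iota\theta=(-\theta_1,\dots,-\theta_{N-1},\theta_N)$ and $\varpi=\theta_N$.

A ray that reaches $0$ along the half-line $\mathbb R_+\theta$ leaves in the direction $\iota\theta$. For a diffeomorphism $\Phi$, the unitary map $\Phi_*$ on $L^2$ is defined by $|\mathrm{Jac}\,\Phi|^{1/2}\,(\Phi_*f)\circ\Phi=f$.

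Let $d=2\kappa+1$, which is $N-1$ or $N+1$. A *profile* is a function $q$ on $S^d$ that depends only on $(\theta_1,\theta_2)$. We also regard it as a function on $\mathbb S$. We put $q^*(\theta)=\overline{q(-\theta)}$, and denote by $\Pi_\ell$ the projection on the harmonics of degree $\ell$ of $S^d$. Then $\|\varpi q\|_{L^2(\mathbb S)}$ is a constant multiple of $\|q\|_{L^2(S^d)}$. Also, $\varpi\Pi_\ell q$ is a Dirichlet eigenfunction on $\mathbb S$ with eigenvalue $(\ell+\kappa)^2-(N-2)^2/4$. In case (B) these facts follow from the usual reduction of functions of $\mathbb R^{N+2}$ that are radial in the last three variables.

A profile is *admissible* if
$$\Pi_\ell q=e^{2i\beta_\ell}\,\Pi_\ell q^*\qquad\text{for all }\ell\ge0.\tag3$$

**Lemma 1 (waves near the pole).** *Let $q$ be an admissible finite sum of harmonics, and let $\vartheta=\pi\kappa/2+\pi/4$. There are real solutions $W_k$ of $(\Delta+\lambda/|x|^2+k^2)W_k=0$ such that, on compact subsets of $\{r>0\}$,*
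$$W_k=r^{(1-N)/2}\,\mathrm{Re}\big(e^{i(kr-\vartheta)}\varpi q\big)+O(1/k),$$
*and the gradient of the remainder is $O(1)$. Moreover $\chi W_k\in D(A_\lambda)$ if $\chi$ is a cut-off of small support equal to $1$ near $0$.*

*Proof.* By (3), $Y_\ell=i^\ell e^{-i\beta_\ell}\Pi_\ell q$ is real. Take
$$W_k=(\pi k/2)^{1/2}\,r^{1-N/2}\sum_\ell J_{\mu_\ell}(kr)\,\varpi Y_\ell$$
and use $J_\mu(t)=(2/\pi t)^{1/2}\cos(t-\pi\mu/2-\pi/4)+O(t^{-3/2})$ and its derivative. The behaviour $r^{\mu_\ell+1-N/2}$ at the origin is the one selected by the Friedrichs extension. For $\mu_0=0$ this is checked with a logarithmic cut-off, as in [4, 23]. $\square$

The next theorem is the core of the construction. It gives a return map that reproduces an admissible profile and has no trapped orbit.

**Theorem 2 (a closed profile).** *Assume (2). There exist*

- *a smooth admissible profile $q\ne0$;*
- *disjoint compact connected regions $K_0,K_0',\dots,K_J,K_J'$ of $\mathbb S$, with piecewise smooth boundary and union $K$;*
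- *smooth diffeomorphisms $\Phi_j:K_j\to K_j'$, real numbers $\alpha_j$, and a direction $e\in\mathbb S\setminus K$ with $e_N>0$,*

*with the following properties. Let $\Phi$ be the involution of $K$ given by the maps $\Phi_j^{\pm1}$, and let $\psi=\iota\circ\Phi$.*

*(i) The function $f=\varpi q$ vanishes outside $K$, and $\bar f=e^{i\alpha_j}\Phi_{j*}f$ on $K_j'$.*

*(ii) Every orbit of $\psi$ leaves $K$. In case (I), $-e\in K$ and its orbit leaves $K$ at a point other than $e$.*

*(iii) Each $\Phi_j$ extends to an embedding of a closed spherical cap of $S^{N-1}\setminus\{e\}$ into $S^{N-1}\setminus\{e\}$.*

*Proof.* We work on $S^d$ and pass to $\mathbb S$ at the end. Write $q=p+ig$ with $p=p^*$ and $g=g^*$. Then (3) reads $\cos\beta_\ell\,\Pi_\ell g=\sin\beta_\ell\,\Pi_\ell p$. Let $\langle\cdot\rangle$ denote the mean on $S^d$, and set
$$a_0=\cot\beta_0,\qquad \mathcal R=\sum_{\ell\ge1}\frac{\sin\beta_0\,\sin\beta_\ell}{\sin(\beta_0-\beta_\ell)}\,\Pi_\ell .$$
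When $\langle g\rangle=1$, admissibility is equivalent to
$$g=1+\mathcal R(p-a_0g),\qquad\langle p\rangle=a_0.\tag4$$

For large $\ell$ the multiplier of $\mathcal R$ is an analytic function of $1/(\ell+\kappa)$ that vanishes at $0$. The numbers $\ell+\kappa$ are the eigenvalues of $(\kappa^2-\Delta_{S^d})^{1/2}$, so $\mathcal R$ is a pseudodifferential operator of order $-1$ [20]. It therefore maps $L^\infty$ to $C^{1/2}$, and $C^\varrho$ to $C^{\varrho+1}$ for non-integer $\varrho>0$ [21, Ch. 13].

Given $g$ and a real parameter $a$, we shall build $q$ with $q-q^*=2ig$, so that (i)–(iii) hold and $p$ oscillates rapidly around $ag$. We then solve (4) by a fixed point argument.

*Step 1: the cells.* Choose $n\ge3$ with $\cot(\pi/n)\ge2(|a_0|+1)$. Let $w_0=\mathbf 1_{[0,n]}*\phi$, where $\phi\ge0$ is a mollifier supported in $(-\frac18,\frac18)$. Put $\Lambda=n\cot(\pi/n)/\|w_0\|_2^2$, so that $\Lambda\ge\cot(\pi/n)$. For $\alpha=\pm2\pi/n$ we have
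$$\sum_{m\in\mathbb Z}w_0(\tau+m)=n,\qquad\sum_{m}e^{-im\alpha}w_0(\tau+m)=\sum_m e^{-2im\alpha}w_0(\tau+m)=0,\tag5$$
$$2i\int w_0(\tau)\Big[\tfrac12w_0(\tau)+\sum_{m\ge1}e^{im\alpha}w_0(\tau-m)\Big]d\tau=\mp\Lambda\|w_0\|_2^2.\tag6$$
Indeed, the real part of the integral in (6) vanishes by (5). Its imaginary part is $\sum_{m=1}^{n-1}(n-m)\sin m\alpha=\pm\frac n2\cot\frac\pi n$.

Let $\varepsilon$ be small. Let $J$ be an even integer, large in terms of $\varepsilon$, and put $\delta=2/J$ and $\eta=\varepsilon^2\delta/100$. The constants $C$ and $O(\cdot)$ below do not depend on $\varepsilon$ or $\delta$. Let $\mathcal B\subset C^1\times\mathbb R$ be the closed convex set of pairs $(g,a)$, with $g$ a profile, such that
$$g=g^*,\quad\langle g\rangle=1,\quad\|g-1\|_\infty\le\tfrac12,\quad\|\nabla g\|_\infty\le\delta^{-1/(2d)},\quad|a-a_0|\le a_1.$$
Here $a_1=\min\big(1,(6\|\mathcal R\|_{L^\infty\to L^\infty})^{-1}\big)$. Fix $(g,a)\in\mathcal B$.

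Write $\theta=(\theta_1,\sqrt{1-\theta_1^2}\,\omega)$. Let $s\in[-1,1]$ be the odd increasing function of $\theta_1$ for which the measure of $S^d$ is proportional to $ds\,d\omega$. Define $0=s_0<\dots<s_J=1$ and angles $\alpha_j$ by
$$s_j-s_{j-1}=\frac\delta2\Big(1-(-1)^j\frac a\Lambda\Big),\qquad\alpha_j=(-1)^j\frac{2\pi}n\qquad(1\le j\le J).$$
These lengths lie in $[\delta/4,3\delta/4]$.

We first deal with the axis. Let $D\subset\{2\eta<s<10\eta\}$ be a closed spherical ball of radius comparable to $\eta$, centred in the $(\theta_1,\theta_2)$-plane. Let $K_0\subset\{s>1-\eta\}$ be the ball of the same radius centred at $s=1$. Let $\psi_0$ be the rotation of that plane which takes $K_0$ to $D$. Choose a cut-off $\chi_0(s)$ supported inside $K_0$ and equal to $1$ for $s\ge1-2\eta'$, where $\eta'$ is comparable to $\eta^d$. Set
$$\alpha_0=0,\qquad q_0=2i\chi_0g,\qquad u_0=\psi_{0*}q_0,\qquad h_0=(q_0-u_0)/2i.$$
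Then $g-h_0-h_0^*$ vanishes for $|s|\ge1-2\eta'$.

The *cells* are the bands
$$I_j=\{s_{j-1}-\eta\le s\le s_j+\eta\}\quad(1\le j<J),\qquad I_J=\{s_{J-1}-\eta\le s\le1-\eta'\}.$$
Using translates of one cut-off at scale $\eta$, choose $\chi_j(s)$ with $\sum_{j\ge1}(\chi_j(s)+\chi_j(-s))=1$, so that $h_j=\chi_j\,(g-h_0-h_0^*)$ is supported inside $I_j$. Then
$$g=\sum_{j=0}^J(h_j+h_j^*),\qquad |h_j|\le 3.\tag7$$

The *entrance* and the *exit* of a cell are its left and right sub-bands of $s$-length $\varepsilon^2\delta/8=12.5\,\eta$. They contain the overlaps with the neighbouring cells (with $-I_1$ counted as a neighbour of $I_1$), the ball $D$, and $K_0\cap I_J$. On the rest of $I_j$ we have $h_j=g$ and, for $\delta$ small,
$$\delta|\partial_sg|\le C\delta\,\eta^{1/d-1}\delta^{-1/(2d)}\le\varepsilon.\tag8$$

*Step 2: transport in one cell.* Fix $j\ge1$ and $\omega$. Write $I,h,\alpha$ for $I_j,h_j,\alpha_j$, and let $|I|$ be the $s$-length of $I$. Let $g_I$ be the value of $g$ at the middle of $I$ on the meridian $\omega$. For a continuous $1$-periodic complex function $z$ with $|z|\le\frac12$, put
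$$v_z=w_0\big(1+\mathrm{Re}(ze^{i\alpha\tau})\big),\qquad w=\varepsilon+c_zv_z,\qquad\Theta(\tau)=\min_Is+\delta\int_{-1/4}^\tau w^2 .$$
The number $c_z>0$ is chosen so that $\Theta$ maps $[-\frac14,n+\frac14]$ onto the $s$-range of $I$. It depends smoothly on $z$, and $c_z$, $1/c_z$ and the differential of $c_z$ are $O(1)$. The intervals $[-\frac14,-\frac18]$ and $[n+\frac18,n+\frac14]$ are mapped onto the entrance and the exit, and there $\Theta$ does not depend on $z$.

Let $H(\tau)=2i\,w(\tau)\,h(\Theta(\tau),\omega)$, extended by zero. We want
$$\sum_{m\in\mathbb Z}e^{-i\alpha(\tau+m)}H(\tau+m)=0\quad\text{for all }\tau.\tag9$$
By (5), $\sum_me^{-i\alpha(\tau+m)}v_z(\tau+m)=\frac n2z(\tau)$. So (9) is equivalent to
$$z(\tau)=-\frac2{ng_I}\sum_me^{-i\alpha(\tau+m)}\Big[v_z\,(h\circ\Theta-g_I)+\frac\varepsilon{c_z}\,h\circ\Theta\Big](\tau+m).\tag{10}$$
The differential of $\Theta$ with respect to $z$ is $O(\delta)$, and it vanishes over the entrance and the exit. By (8), the right-hand side of (10) and its differential in $z$ are therefore $O(\varepsilon)$ in the uniform norm. Thus (10) has a unique solution, and $z=O(\varepsilon)$.

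With this $z$, let $Q(\tau)=\sum_{m\ge0}e^{im\alpha}H(\tau-m)$. By (9), $Q$ is supported inside $(-\frac14,n-\frac34)$. Define
$$K_j=\{(\Theta(\tau),\omega):-\tfrac14\le\tau\le n-\tfrac34,\ \omega\in S^{d-1}\},\qquad\psi_j(\Theta(\tau),\omega)=(\Theta(\tau+1),\omega),$$
$$q_j(\Theta(\tau),\omega)=Q(\tau)/w(\tau),\qquad u_j=q_j-2ih_j,$$
where $\Theta$ now depends on $\omega$ as well. By uniqueness, $q_j$ and $u_j$ are profiles. Since $Q-H=e^{i\alpha}Q(\cdot-1)$ and $\Theta'=\delta w^2$,
$$u_j=e^{i\alpha_j}\psi_{j*}q_j.\tag{11}$$

We need three further properties.

(a) *Size and mean.* For $\tau\le\frac34$ we have $q_j=2ih_j$. For $\frac34\le\tau\le n-\frac34$ the function $w$ is bounded below. Hence $|q_j|\le C$. Next, $w=c_zw_0+O(\varepsilon)$, $H=2ic_zg_Iw_0+O(\varepsilon)$ and $\delta c_z^2\|w_0\|_2^2=|I|+O(\varepsilon\delta)$. So (6) gives
$$\int(q_j-ih_j)\,ds=\delta\int\big(Q-\tfrac12H\big)w\,d\tau=-(-1)^j\Lambda|I|\,g_I+O(\varepsilon\delta).\tag{12}$$

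(b) *Dependence on the data.* As the fixed point of a uniform contraction, $z$ depends continuously on $(g,a)$, and so does $q_j$ in the uniform norm. For the same reason $z$ is $C^1$ in $\omega$, with $|\partial_\omega z|\le C\|h\|_{C^1}$. Once $c_z$ and $\Theta$ are known, (10) is for each $\tau$ a real-linear system for $z(\tau)$ that is $O(\varepsilon)$-close to the identity. Differentiating it bounds $\partial_\tau z$. Now $w\ge\varepsilon$, and the cut-offs and the coordinates on the cells have derivatives bounded by fixed powers of $1/\eta$. Hence $\|q_j\|_{C^1}\le C_\varepsilon\delta^{-b}$, where $b$ depends only on $d$.

(c) *Regularity.* Suppose $g\in C^\varrho$ with $\varrho>1$ not an integer. By the implicit function theorem, $c_z$ and the values $\Theta(m)$ are $C^\varrho$ in $\omega$. Solving the linear system above for $z(\tau)$ shows that the functions $\Theta(\cdot+m)$ satisfy a system of ordinary differential equations. Its right-hand side is $C^\varrho$ in $\tau$, in the unknowns and in $\omega$. So $\Theta$, $\Theta'$ and $q_j$ are $C^\varrho$ in $(\tau,\omega)$.

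*Step 3: the fixed point.* Put $q=\sum_{j=0}^J(q_j+u_j^*)$ and $p=q-ig$. By (7), $q-q^*=2ig$, and therefore $p=p^*$. The supports of the terms of $q$ are disjoint (see Step 4), so $\|p\|_\infty\le C$.

Add (12) for two consecutive cells. The choice of their lengths gives, on every meridian,
$$\int_{s_{2m-2}}^{s_{2m}}(p-ag)\,ds=O(\varepsilon\delta).$$
Here we used that the overlaps have length $O(\eta)$ and that $g$ varies by $O(\varepsilon)$ on these arcs. The same estimate holds for $s\le0$ by symmetry. Consequently $p-ag\to0$ weakly-$*$ in $L^\infty$ as $\varepsilon\to0$, uniformly on $\mathcal B$. Since $\mathcal R$ maps $L^\infty$ to $C^{1/2}$, for $\varepsilon$ small we get
$$\|\mathcal R(p-ag)\|_\infty\le\tfrac14,\qquad|\langle p-ag\rangle|\le a_1.$$

Fix such an $\varepsilon$. Choose $\varrho\in(0,1)$ with $\max(b,1)\varrho<1/(2d)$. By (b) and interpolation, for $\delta$ small,
$$\|\mathcal R(p-a_0g)\|_{C^{1+\varrho}}\le C\|p-a_0g\|_{C^\varrho}\le C_\varepsilon\delta^{-\max(b,1)\varrho}\le\delta^{-1/(2d)}.$$
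Also $\|(a-a_0)\mathcal Rg\|_\infty\le\frac14$, and $\langle p-ag\rangle$ is real. Thus
$$(g,a)\longmapsto\big(1+\mathcal R(p-a_0g),\ a_0-\langle p-ag\rangle\big)$$
is a continuous map from $\mathcal B$ into a compact subset of $\mathcal B$. Schauder's theorem gives a fixed point, which solves (4). So $q$ is admissible, and $q\ne0$ because $g\ne0$. By (c) and (4), $g\in C^\varrho$ implies $g\in C^{\varrho+1}$. Hence $g$, $q$ and the maps $\psi_j$ are smooth.

*Step 4: conclusion.* Put $\Phi_j=-\psi_j$ and $K_j'=\Phi_j(K_j)$ for $0\le j\le J$. For $j\ge1$, the set $K_j$ misses the exit of $I_j$ and $\psi_j(K_j)$ misses its entrance. Hence the $K_j$ are disjoint and lie in $\{s\ge-\eta\}$, while the $K_j'$ are disjoint and lie in $\{s<-2\eta\}$. On $K_j$ we have $q=q_j$, and on $K_j'$ we have $q=u_j^*$. So (11) gives (i).

Choose $e$ with $s(e)=-3\eta/2$ and $e_N>0$. For $j\ge1$, extend $\psi_j$ along each meridian as an increasing map from $\{s\ge-\eta\}$ into $\{s>2\eta\}$, equal to the identity near $s=1$. This gives (iii), which is obvious for $j=0$.

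To prove (ii), give the point $-(\Theta(n-\tau,\omega),\omega)$ of the reflected cell $-I_j$ the coordinate $\tau$. Define the entrance and the exit of $-I_j$ by $\tau\le-\frac18$ and $\tau\ge n+\frac18$, as for $I_j$. In each of the $2J$ cells, $\{\tau\le n-\frac34\}$ is a component of $K$, on which $\psi$ is the shift $\tau\mapsto\tau+1$. All other points of $K$ in that cell lie in its exit.

An orbit therefore crosses its cell and then either leaves $K$ or arrives in the entrance of the next cell, in $K_0$, or in $K_0'$. The map $\psi$ sends $K_0$ into the entrance of $I_1$. It sends $K_0'$ onto $-K_0$, whose points in $K$ belong to the entrance of $-I_J$. So every orbit leaves $K$ or reaches an entrance. After $n$ steps from an entrance we have $\tau\in[n-\frac14,n-\frac18]$, and such a point is outside $K$. Finally, $-e$ is in the entrance of $I_1$, so its orbit leaves $K$ at a point with $s>0$.

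In case (I) the proof is complete. In case (B), all these objects descend to $\mathbb S$ under the map that replaces the last three coordinates by their Euclidean norm. This map turns $-\mathrm{id}$ into $\iota$, and the measure of $S^d$ into a multiple of $\varpi^2d\theta$. So (i)–(iii) are preserved. $\square$

We now realize $\Phi$ by mirrors. Two mirrors realize any gradient map between parallel beams [9, 17]. Plakhov, Tabachnikov and Treschev [17] factor diffeomorphisms of the plane locally into gradient maps. We need a global factorization in every dimension.

**Lemma 3 (factorization).** *Every smooth embedding of a closed ball of $\mathbb R^m$ into $\mathbb R^m$ is the restriction of a finite composition of smooth gradient diffeomorphisms of $\mathbb R^m$.*

*Proof.* The embedding is isotopic to the identity or to a reflection, and both are gradient maps. By the isotopy extension theorem [10, Ch. 8], it suffices to treat a diffeomorphism supported in a fixed cube and $C^2$-close to the identity. After periodization, this is $\mathrm{id}+X$ with $X$ smooth, periodic and small in $C^{3/2}$.

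Choose positive definite matrices $S_1,\dots,S_M$ whose inverses span the symmetric matrices. Put $L_{2j}=\mathrm{Id}$, $L_{2j-1}=S_j$ and $D_j=L_{j-1}L_j$. We look for maps $w_j=L_j(\mathrm{id}+X_j)$, $0\le j\le2M$, with $X_j$ small and periodic, $X_0=0$ and $X_{2M}=X$, such that each form $w_j\cdot dw_{j-1}$ is closed. The maps $w_j\circ w_{j-1}^{-1}$ are then the required gradient diffeomorphisms.

Since $D_j$ is symmetric, the closedness conditions read
$$d\big[D_j(X_{j-1}-X_j)\cdot dy+X_{j-1}\cdot D_j\,dX_j\big]=0,\qquad1\le j\le2M.$$
The left-hand side is a smooth map from periodic $C^{3/2}$ fields to exact periodic $2$-forms of class $C^{1/2}$. We invert its linearization at $0$ in $X_1,\dots,X_{2M-1}$.

Write the given $2$-forms as $d(b_j\cdot dy)$, with $b_j\in C^{3/2}$ of mean zero. It suffices to solve $X_{j-1}-X_j=D_j^{-1}(b_j+\nabla\phi_j)$ with $X_0=X_{2M}=0$. This is possible if $\sum_jD_j^{-1}(b_j+\nabla\phi_j)=0$. Take $\phi_j=\mathrm{div}(D_j^{-1}Y)$. We obtain a constant-coefficient system for $Y$ with symbol $-\sum_j(D_j^{-1}\xi)\otimes(D_j^{-1}\xi)$. It is elliptic, because the vectors $D_j^{-1}\xi$ span $\mathbb R^m$ for $\xi\ne0$. Schauder estimates then give a bounded right inverse that commutes with translations.

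The implicit function theorem yields $X_j\in C^{3/2}$ as smooth, translation-equivariant functions of $X$. Applying them to the translates of the smooth field $X$ shows that the $X_j$ are smooth, a device that goes back to [8]. $\square$

**Theorem 4 (the domain).** *For the data of Theorem 2 there exist a domain $\Omega$, of type (I) or (B) respectively, an open set $\Gamma_0\subset\Gamma$ with $0\notin\overline{\Gamma_0}$, and rationally independent numbers $l_0,\dots,l_J$, with the following properties.*

*(i) For $\theta\in K_j$, the ray $\gamma_\theta$ leaving $0$ in the direction $\theta$ returns to $0$ along $\mathbb R_+\Phi_j\theta$ at time $l_j$, after a fixed number of transversal reflections.*

*(ii) The union $\Sigma$ of these rays does not meet $\Gamma_0$. If $\theta$ is interior to $K_j$ in $S^{N-1}$, then $\gamma_\theta$ does not meet $\overline{\Gamma_0}$. At most one of the rays passes through $0$ between its endpoints.*

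*(iii) $\Gamma_0$ satisfies GCC.*

*Proof. Step 1: the mirrors.* Write $x=y+ze$ with $y\perp e$, and call $e$ vertical. Let $\mathcal P$ be the stereographic projection from $e$ onto $e^\perp$. The paraboloid $|x|=1+z$ reflects the ray issued from $0$ in the direction $\theta$ into the vertical ray above $\mathcal P(\theta)$. The length from $0$ to a given height does not depend on $\theta$. The part of the paraboloid seen in the directions of $K$ is our first mirror, the *dish*.

Fix a unit vector $e'\perp e$ and a large number $L$. For a gradient diffeomorphism $G=\nabla\varphi$ of $e^\perp$, put $Y=Le'+G(y)-y$. Following [17, Theorem 1], consider the *periscope* formed by the two hypersurfaces
$$y+z_1(y)e,\qquad Le'+G(y)+z_2(y)e,$$
$$z_1=z_0+e'\cdot y+\frac{\varphi(y)-|y|^2/2}L,\qquad z_2=z_1+\frac{|Y|^2-L^2}{2L}.$$
We have $dz_1=Y\cdot dy/L$ and $dz_2=Y\cdot dG/L$. So the tangent planes at corresponding points are parallel, and the chord between these points has the direction of the reflected vertical. Its length is $L+z_2-z_1$. The periscope therefore turns the vertical ray above $y$ into the vertical ray above $Le'+G(y)$, with the constant delay $L$. For $G=-\mathrm{id}$, all the chords pass through the point $\frac L2e'+z_0e$.

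Let $P$ be the reflection of $e^\perp$ that reverses $e'$. By Theorem 2(iii) and Lemma 3, on $\mathcal P(K_j)$ we can write
$$P\circ\mathcal P\circ\Phi_j\circ\mathcal P^{-1}=G_m\circ\dots\circ G_1,\qquad G_1=G_2=-\mathrm{id},$$
where each $G_i$ is a gradient diffeomorphism. Place the corresponding periscopes in a staircase, each shifted by $Le'+Le$ from the previous one, the first starting above the dish. At a height $L$ above the last one, add two plane mirrors that turn the beam into the direction $-e'$ and then down towards the dish. These two act on cross-sections as $P$. Keep only the parts of the mirrors that are hit by the rays from $K_j$, and call the result the *$j$-th branch*. The beam leaves the dish above $\mathcal P(K_j)$ and comes back above $\mathcal P(K_j')$, as (i) requires.

Put the branches in ranges of heights at distance at least $L$ from each other. Adjust the heights of their plane mirrors so that the lengths $l_j$ are rationally independent. Let $\mathcal M$ be the union of all the mirrors, and let $\mathbf n$ be the unit normal on their reflecting side. For $\theta\in K_j'$, let $\gamma_\theta$ be the reverse of $\gamma_{\Phi\theta}$.

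The set $\Sigma$ lies within a distance $O(1)$, independent of $L$, of a skeleton made of the vertical axis and the staircases. Each branch mirror sits at a corner of this skeleton. It is part of a graph over a ball, whose normal is within $O(1/L)$ of the bisector of that corner. The sets $\mathcal P(K_j)$ and $\mathcal P(K_j')$ are disjoint, and the paraboloid is convex. So for $L$ large the rays meet the mirrors, even slightly enlarged, only at the intended reflections. In particular $\Sigma$ has no points just behind a mirror. The only segment that can pass through $0$ in mid-flight is the vertical one above $\mathcal P(-e)=0$, and this occurs only in case (I).

*Step 2: no curve is trapped in $\Sigma$.* In case (B), add the point $0$ to the dish, with $\mathbf n(0)=(0,\dots,0,1)$. On the dish $\mathbf n\cdot e>0$. Thus on each mirror, $\mathbf n$ has a scalar product bounded below by a positive constant with some fixed vector. We claim that there is no Lipschitz curve $x:\mathbb R\to\Sigma$ with
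$$|\dot x|=1\ \text{a.e.},\qquad\ddot x=\mathbf n(x)\,\sigma,\tag{13}$$
where $\sigma\ge0$ is a measure carried by the times at which $x$ is on a mirror.

Suppose that such a curve exists. If after some time it touched only one mirror, one component of $\dot x$ would be monotone and $\sigma$ would be finite. Then $\dot x$ would converge to a unit vector, which is impossible in a bounded set. So after any time the curve contains a straight segment joining two different mirrors.

Such a segment follows the skeleton, with a direction within $O(1/L)$ of $\pm e$ or $\pm e'$. At least one of its ends is on a branch mirror, which it meets transversally. There (13) forces specular reflection, and the adjacent segment follows the other edge of the corner. Continuing forwards and backwards in time, we see that the curve runs through the whole branch. In particular it joins the two mirrors of the first periscope. Near the common point of the chords of that periscope, $\Sigma$ is the double cone formed by these chords. So the curve follows one of the chords exactly, and hence coincides with some $\gamma_\theta$.

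At the end of $\gamma_\theta$ the curve leaves $0$ in the direction $\psi\theta$. In case (B) this uses that $\Sigma\subset\{x_N\ge0\}$ near $0$. If $\psi\theta\in K$, the curve follows $\gamma_{\psi\theta}$. By Theorem 2(ii), it eventually leaves $0$ in a direction outside $K$. It then misses the dish, so it must go straight to a branch mirror. By the previous paragraph it lies on a vertical segment of one of our rays.

This is impossible in case (B). In case (I) it forces the direction to be $e$, and the curve continues along $\gamma_{-e}$. It then follows the orbit of $-e$, which leaves $K$ at a point other than $e$. This contradiction proves the claim.

*Step 3: the domain.* For small $\varsigma>0$, choose a smooth connected domain $\Omega_\varsigma$ that lies in the $\varsigma$-neighbourhood of $\Sigma$, contains $\Sigma\setminus\mathcal M$, and coincides near $\mathcal M$ with the reflecting side of the enlarged mirrors. To obtain it, extend the signed distance to the mirrors to a smooth function that is positive on $\Sigma\setminus\mathcal M$ and negative outside that neighbourhood. Make $0$ a regular value by Sard's theorem, and take a component of the set where the function is positive.

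In case (B), remove a very small smooth convex body contained in $\{x_N\le0\}$, whose intersection with $\{x_N=0\}$ is a disc $E$ centred at $0$. In case (I), let $E=\emptyset$. Put $\Gamma_0=\partial\Omega_\varsigma\setminus(\mathcal M\cup E)$. Then (i) and (ii) hold.

A generalized ray is a unit-speed Lipschitz curve with $\ddot x=-\nu(x)\sigma$, where $\sigma\ge0$ is carried by its transversal and strictly gliding contacts [11, §24.3]. Suppose that GCC fails along a sequence $\varsigma\to0$. We then obtain rays of length $1/\varsigma$ whose measures $\sigma$ are carried by $\mathcal M\cup E$. By the monotonicity used in Step 2, these measures are uniformly bounded on time intervals of length $1$. So the velocities are locally bounded in $BV$, and a subsequence converges to a curve in $\Sigma$ satisfying (13). This contradicts Step 2, so $\Omega=\Omega_\varsigma$ has all the required properties for $\varsigma$ small. $\square$

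**Theorem 5 (invisible quasimodes).** *Assume (2), and let $\Omega,\Gamma_0,\Sigma$ be as in Theorem 4. For every neighbourhood $U$ of $\Sigma$ there are $k_m\to\infty$ and real functions $y_m\in D(A_\lambda)$, supported in $U$ and vanishing near $\overline{\Gamma_0}$, such that*
$$\|y_m\|_{L^2}=1,\qquad\|(A_\lambda-k_m^2)y_m\|_{L^2}=o(k_m).$$

*Proof.* Fix a radial cut-off $\chi$ equal to $1$ near $0$, with support so small that Lemma 1 applies and $\operatorname{supp}\chi\subset U\setminus\overline{\Gamma_0}$. Let $\epsilon>0$. Choose a partial sum $\tilde q$ of the harmonic expansion of $q$ with $\|\varpi\tilde q-f\|_{L^2}\le\epsilon$. It is admissible, and we let $W_k$ be given by Lemma 1 for $\tilde q$. Choose smooth functions $F_j$, supported in the interior of $K_j$ in $S^{N-1}$, with $\|F_j-f\|_{L^2(K_j)}\le\epsilon$. We may assume that they vanish near the exceptional direction of Theorem 4(ii).

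We use the leading term of geometric optics along the rays $\gamma_\theta$, $\theta\in\operatorname{supp}F_j$. It is reflected with a change of sign at the mirrors, and continued through caustics by Maslov's canonical operator [6, 15]. No caustic meets a mirror, since each mirror is parametrized by $\theta$ and is met transversally.

This construction gives a function $V_j$ that is a sum of terms attached to the successive segments of the rays. It is supported as close to these rays as we wish, and it vanishes on the mirrors. Away from the two ends of the rays, $V_j$ and $(\Delta+k^2)V_j$ are bounded in $L^2$ as $k\to\infty$. Since amplitudes are transported as half-densities, the first and last terms near $0$ are
$$r^{(1-N)/2}e^{i(kr-\vartheta)}F_j,\qquad \zeta_je^{ikl_j}\,r^{(1-N)/2}e^{-i(kr+\vartheta)}\Phi_{j*}F_j.$$
The factor $\zeta_j$ has modulus one and collects the signs and the Maslov index. It is constant because $K_j$ is connected.

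By Kronecker's theorem there is a sequence $k\to\infty$ along which $\zeta_je^{ikl_j}\to e^{i(\alpha_j+2\vartheta)}$ for every $j$. Along this sequence, the real parts of all the first and last terms add up to $r^{(1-N)/2}\mathrm{Re}(e^{i(kr-\vartheta)}\tilde f)$, where
$$\tilde f=\sum_j\big(F_j+\overline{e^{i\alpha_j}\Phi_{j*}F_j}\big)+o(1).$$
By Theorem 2(i), $\|\tilde f-f\|_{L^2}\le C\epsilon+o(1)$.

Multiply the first and last terms of $V_j$ by $1-\chi$, and call the result $\tilde V_j$. Put
$$y=\chi W_k+\sum_j\mathrm{Re}\,\tilde V_j.$$
Each $\tilde V_j$ vanishes near $0$, so the potential is bounded on its support. Hence $y\in D(A_\lambda)$ and
$$(A_\lambda-k^2)y=-[\Delta,\chi]\Big(W_k-r^{(1-N)/2}\mathrm{Re}\big(e^{i(kr-\vartheta)}\tilde f\big)\Big)+O_\epsilon(1)\quad\text{in }L^2.$$
By Lemma 1, the norm of the right-hand side is at most $k(C\epsilon+o(1))$, with $C$ independent of $\epsilon$.

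Some $f|_{K_j}$ is nonzero. In the $j$-th branch, away from the mirrors and from the vertical axis, $y$ is the real part of a single oscillating beam. Thus $\|y\|_{L^2}\ge c>0$ for small $\epsilon$ and large $k$, with $c$ independent of $\epsilon$. We let $\epsilon\to0$, take a diagonal sequence and normalize. $\square$

## 3. Applications to controllability

Let $\Gamma_0\subset\Gamma$ be open, with $0\notin\overline{\Gamma_0}$. The controlled wave equation is
$$\begin{cases}u_{tt}-\Delta u-\lambda u/|x|^2=0&\text{in }(0,T)\times\Omega,\\ u=h\,\mathbf 1_{\Gamma_0}&\text{on }(0,T)\times\Gamma,\\ (u,u_t)|_{t=0}=(u_0,u_1)\in L^2(\Omega)\times H_\lambda',\end{cases}\tag{14}$$
with $h\in L^2((0,T)\times\Gamma_0)$. Its solutions are defined by transposition. The adjoint system is
$$v_{tt}+A_\lambda v=0,\qquad(v,v_t)|_{t=0}=(v_0,v_1)\in H_\lambda\times L^2(\Omega).\tag{15}$$
By the Hilbert Uniqueness Method [14], exact controllability and null controllability of (14) in time $T$ are both equivalent to the observability inequality
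$$\|v_0\|_{H_\lambda}^2+\|v_1\|_{L^2}^2\le C\int_0^T\!\!\int_{\Gamma_0}\Big|\frac{\partial v}{\partial\nu}\Big|^2d\sigma\,dt.\tag{16}$$

We shall use the following hidden regularity estimate. If $w_{tt}+A_\lambda w=F$ and $w$ has zero initial data, then
$$\sup_{[0,T]}\big(\|w\|_{H_\lambda}+\|w_t\|_{L^2}\big)+\Big\|\frac{\partial w}{\partial\nu}\Big\|_{L^2((0,T)\times\Gamma_0)}\le C_T\|F\|_{L^1(0,T;L^2)}.\tag{17}$$
The first term is bounded by the energy estimate. The second is bounded by the classical trace estimate [14], applied after cutting $w$ off near the pole.

**Theorem 6 (lack of observability).** *Let $N\ge3$, and let $\lambda\le\kappa^2$ satisfy (2). In each of the cases (I) and (B), there are a smooth bounded domain $\Omega$ and an open set $\Gamma_0\subset\Gamma$ satisfying GCC such that (16) fails for every $T>0$.*

*Proof.* Take $\Omega$ and $\Gamma_0$ from Theorem 4, and $y_m$ from Theorem 5. As in Ralston's argument [19], we compare an exact solution with an approximate one. Let $v$ solve (15) with data $(0,y_m)$. Then $w=v-k_m^{-1}\sin(k_mt)\,y_m$ has zero initial data, and
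$$w_{tt}+A_\lambda w=-\frac{\sin(k_mt)}{k_m}(A_\lambda-k_m^2)y_m\longrightarrow0\quad\text{in }L^1(0,T;L^2).$$
Since $y_m$ vanishes near $\overline{\Gamma_0}$, we have $\partial_\nu v=\partial_\nu w$ on $\Gamma_0$. By (17), the right-hand side of (16) tends to $0$, while the left-hand side equals $1$. $\square$

By duality we obtain the following.

**Theorem 7 (lack of controllability).** *For the pair $(\Omega,\Gamma_0)$ of Theorem 6 and every $T>0$, there are data $(u_0,u_1)\in L^2(\Omega)\times H_\lambda'$ that no control $h\in L^2((0,T)\times\Gamma_0)$ drives to rest at time $T$ in (14).*

*Remark.* Since $y_m\rightharpoonup0$ in $L^2$, inequality (16) remains false if a compact remainder is added to its right-hand side. It also remains false if a bounded potential is added to $A_\lambda$, since this changes the source term in the proof of Theorem 6 by $O(1/k_m)$.

**Internal observation and damping.** The same quasimodes rule out internal observability and uniform stabilization.

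**Theorem 8 (lack of stabilization).** *For the domain of Theorem 6 there is a relatively open set $\mathcal O\subset\overline\Omega$, met by every generalized ray of some fixed length, with the following properties.*

*(i) For no $T$ does $\int_0^T\!\int_{\mathcal O}|v_t|^2$ control the norm of the initial data in (15).*

*(ii) In case (I), let $b\ge0$ be bounded and vanish outside $\mathcal O$. Let $\mathcal E(t)$ be the energy of a solution of $v_{tt}+A_\lambda v+bv_t=0$. Then $\sup\mathcal E(T)/\mathcal E(0)=1$ for every $T$, where the supremum is over all nonzero solutions.*

*Proof.* Every generalized ray of length $T_0$ meets $\Gamma_0$, which is disjoint from the compact set $\Sigma$. These rays form a compact family [11, §24.3]. So they all meet $\mathcal O=\{x\in\overline\Omega:\operatorname{dist}(x,\Sigma)>\varsigma'\}$ if $\varsigma'$ is small.

By Theorem 5 we may take $y_m=0$ on $\mathcal O$. Then $k_m^{-1}\sin(k_mt)\,y_m$ vanishes on $\mathcal O$, and it solves both equations up to an error that tends to $0$ in $L^1(0,T;L^2)$. Its energy tends to $1$ uniformly in $t$. Both statements now follow from the energy estimate. $\square$
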